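\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,vscale=0.7,hscale=0.8]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem*{cori}{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Bet}{\operatorname{Re}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SL}{\mathrm{SL}}
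\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\SHe}{\mathrm{SH}^{\mathrm{eff}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}

\begin{document}

\title{An Oka principle for principal bundles on projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface over a field of characteristic zero, and let $G$ be a split, simply connected, almost simple group of rank at least two. We prove that the stack of generically trivial $G$-bundles on $X$ is $\A^1$-equivalent to the motivic mapping space from $X$ to $BG$. Thus affine representability survives on projective surfaces, once isomorphism is replaced by deformation. Over $\C$ we deduce that the stack of all $G$-bundles on $X$ has the homotopy type of the space of continuous maps $X\to BG$, for every value of $c_2$ and in all degrees. In particular, its connected components are indexed by $c_2$, and its cohomology is given by the Atiyah--Bott formula. We also determine the homotopy type of the Grassmannian of Hennion, Melani and Vezzosi at an ample divisor.
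\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve and $G$ a simply connected, almost simple group. The stack $\Bun_G(C)$ has the homotopy type of the space of continuous maps from $C$ to $BG$ (\cite{AB}, \cite{Te}). The affine Grassmannian, which classifies bundles trivialized outside a point, has the homotopy type of $\Omega^2BG$. The two statements are linked by Gaitsgory's theorem that the Beilinson--Drinfeld Grassmannian maps to $\Bun_G(C)$ with homologically contractible fibers (\cite{Ga}). Together they form the topological ground of the geometric Langlands program.

Hennion, Melani and Vezzosi (\cite{HMV}) constructed an analog of the Beilinson--Drinfeld Grassmannian for a smooth projective surface $X$. Among their open questions, they ask how its de Rham cohomology is related to that of $\Bun_G(X)$. A first difficulty is to know the cohomology of $\Bun_G(X)$ itself. On a curve, every $\bar\partial$-operator is integrable and the stack is smooth. On a surface, deformations are obstructed, the stack is singular and reducible, and it has no semistable point when $c_2<0$.

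In this paper we show that the homotopy type of $\Bun_G(X)$ is nevertheless the topological one, and that this reflects a motivic statement valid over any field of characteristic zero. Throughout, \emph{$G$ is split, simply connected, almost simple, and of rank $\geq 2$}. Here is a summary of the results.\\

\noindent\textbf{Representability on projective surfaces.} Let $k$ be a field of characteristic zero and $X$ a smooth, projective, geometrically connected surface over $k$. Write $\cB(S)$ for the groupoid of generically trivial $G$-bundles on a smooth scheme $S$, and $\Sing\cB(S)$ for the geometric realization of $\cB(S\times\Delta^\bullet)$, where $\Delta^\bullet$ is the algebraic simplex. Let $\cM(S)$ be the space of maps from $S$ to $BG$ in the motivic homotopy category. The map $\Sing\cB(S)\to\cM(S)$ is known to be an equivalence for $S$ \emph{affine} (\cite{AHW2}).

\begin{thmi}\label{A}
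Let $R$ be the henselization of a smooth $k$-scheme at a point, for instance a finitely generated field extension of $k$. Then
\[\Sing\cB(X_R)\longrightarrow\cM(X_R)\]
is an equivalence. In particular, $\cB(X\times-)\to\cM(X\times-)$ is a motivic equivalence.
\end{thmi}

Two bundles are \emph{$\A^1$-concordant} if they are joined by a chain of objects of $\cB(X\times\A^1)$.

\begin{cori}
The $\A^1$-concordance classes of generically trivial $G$-bundles on $X$ are in natural bijection with $\mathrm{CH}_0(X)$ if $G$ is not symplectic, and with the Chow--Witt group $\widetilde{\mathrm{CH}}{}^2(X)$ if $G$ is symplectic.
\end{cori}

\noindent\textbf{The homotopy type of $\Bun_G(X)$.} Now let $k=\C$. We denote by $\Bun_G(X)$ the stack of \emph{all} $G$-bundles, with no stability condition, and by $|\Bun_G(X)|$ its homotopy type.

\begin{thmi}\label{B}
The map classifying the universal bundle is a weak homotopy equivalence
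\[|\Bun_G(X)|\xrightarrow{\ \sim\ }\Map(X^\an,BG^\an).\]
Consequently:
\begin{enumerate}
\item for every $c\in\Z$, the stack $\Bun_G^c(X)$ of bundles with $c_2=c$ is nonempty and connected;
\item if $H^*(BG^\an,\Q)=\Q[x_1,\dots,x_r]$ with $\deg x_i=2d_i$, then $H^*(\Bun_G^c(X),\Q)$ is the free graded commutative algebra on the K\"unneth components $x_i/\gamma$ of positive degree, with $\gamma$ running through a homogeneous basis of $H_*(X^\an,\Q)$. Its Poincar\'e series is
\[\prod_{i=1}^r\ \prod_{\substack{0\le j\le4\\ j<2d_i}}\bigl(1-(-z)^{2d_i-j}\bigr)^{(-1)^{j+1}b_j(X)}.\]
\end{enumerate}
\end{thmi}

Here $c_2\in H^4(X^\an,\pi_3G^\an)=\Z$ is the topological type. Equivalently, the homotopy fiber of the map in Theorem \ref{B}, which parametrizes the algebraic structures on a given topological $G$-bundle, is weakly contractible.\\

\noindent\textbf{The Grassmannian at an ample divisor.} For an effective divisor $D\subset X$, let $\Gr_D$ be the ind-scheme of $G$-bundles on $X$ trivialized on $X\smallsetminus D$. It is the truncation of the Grassmannian of \cite{HMV} at the flag $(D,\emptyset)$.

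\begin{thmi}\label{C}
Assume that $X\smallsetminus D$ is affine, for instance that $D$ is ample. Then
\[|\Gr_D|\simeq\Map_*\bigl(X^\an/(X\smallsetminus D)^\an,\,BG^\an\bigr).\]
The components of $\Gr_D$ are indexed by $c_2\in\Z$. The rational cohomology of each of them is free on the classes $x_i/\gamma$ of positive degree, for $\gamma$ in a basis of $H_j(X,X\smallsetminus D;\Q)\cong H^{4-j}(D,\Q)$, $2\le j\le4$. On cohomology, the map $\Gr_D\to\Bun_G(X)$ is induced by $H_*(X)\to H_*(X,X\smallsetminus D)$.
\end{thmi}

The quotient is a homotopy cofiber. For $D$ smooth, the right hand side is the space of sections of a bundle over $D$ with fiber $\Omega^2BG^\an$. Theorem \ref{C} answers the question of \cite{HMV} on cohomology at these flags.\\

\noindent\textbf{Flips.} We sketch the proof of Theorem \ref{A}. For a scheme covered by two affines, the statement follows formally from the affine case. A projective surface needs three, and a motivic map to $BG$ is then a cocycle that closes up only along a path $h$ on the triple intersection. We write $h$ as a word in long root elements $\exp(f\chi)$, and we remove its letters one at a time.

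Suppose that $\chi$ comes from a global nilpotent section $\varphi$ of $\ad\cE(n)$. The obstruction to removing the letter lies in $H^2(X,\cO(-n))$, which is large. However, if $\varphi$ has no zero along a hyperplane section, then $\cE$ has an explicit $\A^1$-deformation in which the line $\cO(-n)\subset\ad\cE$ turns into $\cO(n)$. We call it a \emph{flip}. After the flip the obstruction lies in $H^2(X,\cO(n))=0$.

The heart of the proof is the construction of $\varphi$ \emph{in families} (Section \ref{nilp}). This is a nonlinear problem, since $\varphi$ must lie in the minimal nilpotent cone. We solve it by perturbing the coefficients of a word so as to control its leading term at each pole.\\

\noindent\textbf{Leftovers.} The results extend at once to products of groups as above. They do not cover $\SL_2$, because we use that $G(A[t])$ is generated by $G(A)$ and elementary matrices, which fails in rank one. Theorem \ref{B} does not hold for all reductive groups: for $\Gm$, only classes of type $(1,1)$ occur. We do not treat flags $(D,Z)$ with $Z\neq\emptyset$.\\

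\noindent\textbf{Related works.} Affine representability is due to Morel (\cite{Mo}) for vector bundles, and to Asok, Hoyois and Wendt (\cite{AHW1,AHW2}), following Schlichting, in general. Hogadi and Yadav (\cite{HY}) classified vector bundles on projective curves up to concordance. On surfaces, Schwarzenberger (\cite{Sch}) proved the existence of vector bundles with prescribed Chern classes. Str{\o}mme (\cite{Str}) connected rank two bundles on $\mathbb P^2$ through jump deformations, and Asok, Kebekus and Wendt (\cite{AKW}) used these to classify some of them up to concordance. Our flips are close relatives of these deformations. The use of leading terms is modelled on the monic polynomials of the Quillen--Suslin theorem, and lifting a homotopy letter by letter is a familiar device in Oka theory.

Friedlander, Haesemeyer and Walker (\cite{FHW}) compared the semi-topological and topological $K$-theories of a surface, which is an infinite rank, group completed counterpart of Theorem \ref{B}. The Atiyah--Jones conjecture (see \cite{Ta,BHMM}) concerns a different space, the \emph{stable} locus, in a range of degrees that grows with $c_2$; we use no result about it. Del Angel and Neumann (\cite{dAN}) compute the rational homotopy of moduli of $G$-bundles by means of the topological mapping stack. Theorem \ref{B} is the comparison between that stack and the algebraic one. The passage from motivic to topological mapping spaces in Section \ref{betti} rests on \cite{Le,BY,Ba}. It is in the spirit of \cite{ABH}, and we regard it as a tool rather than as a new principle.\\

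\noindent\textbf{Notations.} We fix a very ample $\cO(1)$ on $X$, and call \emph{forms} the sections of its powers. We let $e\in\fg=\operatorname{Lie}G$ be a highest root vector, $\mathbb O$ its adjoint orbit, and $\SL_2\subset G$ the corresponding subgroup. For a $k$-algebra $A$, we denote by $E(A)\subset G(A)$ the elementary subgroup. It is generated by the elements $\exp(ce')$ with $c\in A$ and $e'\in G(k)\cdot e$; for short roots this follows from the commutator formula in type $B_2$ or $G_2$. A \emph{word} is a product $\prod_j\exp(c_je_j)$ of such elements. A \emph{test ring} is a ring $R$ as in Theorem \ref{A}. Cohomology of sheaves is taken in the Nisnevich topology.

\section{Bundles in polyhedral families}

\subsection{Recollection on motivic homotopy theory}
We call \emph{essentially smooth} a noetherian cofiltered limit of smooth $k$-schemes along affine maps, and we extend presheaves to these by continuity. On such a scheme, a generically trivial $G$-bundle is Zariski locally trivial (\cite{FP}). We use freely the results of \cite{Mo} on strictly $\A^1$-invariant sheaves and Postnikov towers, as well as the following four facts.
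\begin{itemize}
\item[(F1)] If $S$ is affine and essentially smooth, every object of $\cB(S\times\A^n)$ is pulled back from $S$, and $\Sing\cB(S)\simeq\cM(S)$. This also holds for $\SL_2$ (\cite[Theorem 5.1.3]{AHW1}, \cite{AHW2}).
\item[(F2)] Geometric realization preserves a homotopy pullback of simplicial spaces if the simplicial set $\pi_0$ of the base is constant (\cite[Lemma 4.2.1]{AHW1}).
\item[(F3)] If $A$ is a regular $k$-algebra, then $G(A[t_1,\dots,t_n])=G(A)\cdot E(A[t_1,\dots,t_n])$ (\cite{St}).
\item[(F4)] The motivic space $BG$ is simply connected, and $\pi_2B\SL_2\to\pi_2BG$ is onto. The sheaf $\pi_2BG$ is $\mathbf K_2^{MW}$ if $G$ is symplectic, and $\mathbf K_2^M$ otherwise (\cite[Theorems 1 and 6]{MS}).
\end{itemize}

\subsection{Two vanishing lemmas}
Let $R$ be a test ring and $M$ a strictly $\A^1$-invariant sheaf.

\begin{lem}\label{cd}
Let $S$ be a smooth $k$-surface and $S'\subset S$ an open subset, possibly empty. Then $H^i(S_R,S'_R;M)=0$ for $i>2$.
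\end{lem}
\begin{proof}
The presheaf of spectra $T\mapsto\mathrm R\Gamma(S\times T,S'\times T;M)$ is an $\A^1$-invariant Nisnevich sheaf. Its homotopy sheaves are therefore strictly $\A^1$-invariant, and they vanish as soon as they vanish on fields. Over a field, the cohomology is computed by the Rost--Schmid complex with supports, which lives in degrees $\le2$. The group in the statement is a stalk of one of these homotopy sheaves.
\end{proof}

\begin{cor}\label{sl2}
If $S$ is a smooth affine $k$-surface, every object of $\cB(S_R)$ is induced from an $\SL_2$-bundle.
\end{cor}
\begin{proof}
By (F4), the fiber of $B\SL_2\to BG$ is simply connected. The obstructions to lifting lie in cohomological degrees $\ge3$, so they vanish. We conclude by (F1).
\end{proof}

\begin{lem}\label{acyclic}
Let $\Lambda$ be an essentially smooth semi-local ring, and let $u,v\in\Lambda$ be such that $\Lambda/u$, $\Lambda/v$ and $\Lambda/(u,v)$ are essentially smooth of the expected codimension. Let $A$ be one of $\Lambda$, $\Lambda[1/u]$, $\Lambda[1/v]$, $\Lambda[1/uv]$. Then every generically trivial bundle on $\Spec A$ under $G$ or $\SL_2$ is trivial, and $G(A[t_1,\dots,t_n])=E(A[t_1,\dots,t_n])$.
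\end{lem}
\begin{proof}
We claim that $H^i(A,M)=0$ for $i>0$. For $A=\Lambda$ this is the exactness of the Gersten complex (\cite{CHK}). The Gysin sequence
\[H^i(\Lambda,M)\to H^i(\Lambda[1/u],M)\to H^i(\Lambda/u,M_{-1})\]
gives the claim for $\Lambda[1/u]$. The Gysin sequence for the divisor $v=0$ in $\Spec\Lambda[1/u]$ then gives it for $\Lambda[1/uv]$.

Since $BG$ and $B\SL_2$ are simply connected, the spaces of maps from $\Spec A$ into them are simply connected. By (F1), all bundles are trivial, and every element of $G(A)$ is joined to $1$ by a chain of elements of $G(A[t])$. Now (F3) gives first $G(A)=E(A)$, and then the last assertion.
\end{proof}

\subsection{Polyhedral parameters}
Let $L$ be a finite ordered simplicial complex, viewed inside a simplex. We denote by $\Delta(L)\subset\Delta^N_k$ the reduced union of the corresponding faces, and by $A[L]$ the ring of functions on $\Spec A\times\Delta(L)$. An element of $A[L]$ is a compatible family of polynomials on the simplices of $L$. Bundles on $S\times\Delta(L)$ are always assumed generically trivial over each simplex.

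\begin{lem}\label{poly}
Let $A$ be as in Lemma \ref{acyclic}.
\begin{enumerate}
\item[(a)] If $L$ is contractible and $S$ is affine and essentially smooth, then any compatible family of objects of $\cB(S\times\Delta(\sigma))$, $\sigma\in L$, is pulled back from $S$. In particular, so is any bundle on $S\times\Delta(L)$.
\item[(b)] If $L$ is contractible, then $G(A[L])=E(A[L])$.
\item[(c)] For any $L$, an element of $G(A[L][t])$ equal to $1$ at $t=0$ lies in $E(A[L][t])$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By (F1), all members of the family are isomorphic to the pullback of one bundle $\cE$ on $S$. These isomorphisms form a principal bundle over $L$ under the simplicial group $\operatorname{Aut}(\cE)(S\times\Delta^\bullet)$. It is a Kan fibration with contractible base, so it has a section.

(b) The simplicial group $G(A[\Delta^\bullet])$ is a Kan complex. Hence an element of $G(A[L])$ extends to $\Delta^N$, where Lemma \ref{acyclic} applies.

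(c) The kernel of $G(A[\Delta^\bullet][t])\to G(A[\Delta^\bullet])$ is a Kan complex, contracted by $t\mapsto\lambda t$. So the element again extends to $\Delta^N$.
\end{proof}

\section{Bundles up to homotopy}\label{data}

\subsection{Setup and notations}
In Sections \ref{data}--\ref{flips} we fix a test ring $R$, and we write $X$ for $X_R$. Products with parameter schemes are taken over $k$.

Choose linear forms $u,v$ over $k$ whose zero loci $C_u,C_v$ are smooth, geometrically irreducible and transverse. Put
\[Z=C_u\cap C_v,\qquad U=X\smallsetminus C_u,\qquad V=X\smallsetminus C_v,\qquad Y=U\cup V=X\smallsetminus Z.\]
Let $\Lambda$ be the semi-local ring of $X$ at the closed points of $Z$. We regard forms as elements of $\Lambda$, by dividing by powers of a linear form $\ell$ invertible on $\Lambda$. We set
\[W=\Spec\Lambda,\quad W_u=\Spec\Lambda[1/u],\quad W_v=\Spec\Lambda[1/v],\quad W_{uv}=\Spec\Lambda[1/uv].\]
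Then $U,V,W$ form a pro-open affine cover of $X$, and Lemma \ref{acyclic} applies to these four rings.

\subsection{Gluing data}

\begin{defin}
A \emph{gluing datum} over a parameter scheme $T$ is a quadruple $(\cE,a,b,h)$, where
\begin{itemize}
\item $\cE$ is a bundle on $Y\times T$;
\item $a$ and $b$ are trivializations of $\cE$ over $W_u\times T$ and $W_v\times T$, viewed as maps from the trivial bundle to $\cE$;
\item $h=h(t)$ is an automorphism of $\cE$ over $W_{uv}\times T\times\A^1$, with $h(0)=1$ and $h(1)=ba^{-1}$.
\end{itemize}
The datum is \emph{strict} if $h=1$.
\end{defin}

Gluing data have no nontrivial automorphisms. Their isomorphism classes form a presheaf of sets $\cD$, with a subpresheaf $\cD^{\mathrm{str}}$ of strict data. A strict datum is the same as a bundle on $X\times T$ with a trivialization over $W\times T$.

\begin{prop}\label{model}
The simplicial sets $\cD^{\mathrm{str}}(\Delta^\bullet)\subset\cD(\Delta^\bullet)$ are the homotopy fibers, over the trivial bundle, of $\Sing\cB(X)\to\cM(W)$ and $\cM(X)\to\cM(W)$.
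\end{prop}
\begin{proof}
The first claim follows from (F1) and (F2). Since $U$, $V$ and $U\cap V$ are affine, the same two facts and Zariski descent give $\Sing\cB(Y)\simeq\cM(Y)$. Applying them once more, the simplicial set $\cD'$ of triples $(\cE,a,b)$ is the homotopy fiber of $\cM(Y)\to\cM(W_u)\times\cM(W_v)$.

By descent, the fiber of $\cM(X)\to\cM(W)$ is the fiber of
\[\cM(Y)\longrightarrow\cM(W_u)\times_{\cM(W_{uv})}\cM(W_v).\]
It is therefore the homotopy fiber of the map
\[\cD'\longrightarrow\Omega\cM(W_{uv})=G(\Lambda[1/uv][\Delta^\bullet]),\qquad(\cE,a,b)\longmapsto a^{-1}b.\]
Let $\Pi$ be the contractible simplicial group of elements of $G(\Lambda[1/uv][\Delta^\bullet][t])$ equal to $1$ at $t=0$. Evaluation at $t=1$ is surjective by Lemma \ref{acyclic}, hence is a Kan fibration. Its pullback to $\cD'$ is $\cD(\Delta^\bullet)$, as one sees by writing $h$ in the trivialization $b$.
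\end{proof}

From now on, $L$ is a contractible complex and $K\subset L$ is a full subcomplex, possibly empty. We put $T=\Delta(L)$ and $T_0=\Delta(K)$, and we let $I$ be the ideal of $T_0$ in $T$. We only consider data over $T$ that are strict over $T_0$. Two of them are \emph{homotopic} if they are joined by a chain of data over $T\times\A^1$ that are strict over $T_0\times\A^1$.

\begin{thm}\label{straighten}
Every gluing datum over $T$ which is strict over $T_0$ is homotopic to a strict one.
\end{thm}

This is the main step toward Theorem \ref{A}. Its proof needs some preparation, and is given in \S\,\ref{proofs}.

\subsection{Root sections}

\begin{defin}
A \emph{root section} of $\cE$ is a section $\chi$ of $\ad\cE$ over $W_{uv}\times T$ which is equal to $e$ in some trivialization. A \emph{letter} is a path $\exp(tf\chi)$, with $\chi$ a root section and $f\in I\cdot\Lambda[1/uv][L]$.
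\end{defin}

\begin{lem}\label{word}
Every gluing datum is homotopic to one in which $h$ is a product of letters.
\end{lem}
\begin{proof}
Put $B=\Lambda[1/uv]$, and use $b$ to view $h$ in $G(B[L][t])$. Let $L'$ be the double of $L$ along $K$. The pair $(h,1)$ is an element of $G(B[L'][t])$ equal to $1$ at $t=0$. By Lemma \ref{poly}(c) it is a word, so
\[h=\prod_j\exp(c_je_j),\qquad 1=\prod_j\exp(c'_je_j),\qquad f_j:=c_j-c'_j\in I\cdot B[L][t].\]
Let $\chi_j=\Ad\bigl(\prod_{i<j}\exp(c'_ie_i)\bigr)e_j$. Then $h(t)=\prod_j\exp(f_j(t)\chi_j(t))$. Define
\[H(x,y)=\prod_j\exp\bigl(xf_j(y)\chi_j(y)\bigr),\qquad J(x,y)=H(x,0)^{-1}H(x,y).\]
We have $J=1$ where $xy=0$, and over $T_0$. Moreover $J(1,t)=h(t)$. The two families
\[J(1-\mu+\mu t,\ t)\qquad\text{and}\qquad J(t,\ t+\mu(1-t)),\qquad\mu\in\A^1,\]
have fixed endpoints, and together they join $h(t)$ to $J(t,1)=H(t,0)^{-1}H(t,1)$. The latter is a product of letters.
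\end{proof}

The \emph{$v$-adic topology} on $\Lambda[1/uv][L]$ has the subgroups $v^M\Lambda[1/u][L]$ as a basis of neighborhoods of $0$. It is a ring topology. It induces a topology on root sections, which does not depend on the trivialization used. The $u$-adic topology is defined symmetrically.

\begin{lem}\label{perturb}
Suppose that $h(t)=h'(t)\exp(tf\chi)$ ends with a letter. If $\chi'$ is a root section close enough to $\chi$, either $v$-adically or $u$-adically, then $(\cE,a,b,h)$ is homotopic to a datum $(\cE,\tilde a,\tilde b,\tilde h)$ with $\tilde h(t)=h'(t)\exp(tf\chi')$.
\end{lem}
\begin{proof}
In the $v$-adic case let $\rho(t)=h(t)^{-1}\tilde h(t)$. In a faithful representation, its entries are polynomials in the coordinates of $\chi'$. Hence $\rho$ is regular over $W_u\times T\times\A^1$ when $\chi'$ is close to $\chi$. It equals $1$ at $t=0$ and over $T_0$. The required homotopy is
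\[\bigl(\cE,\ \rho(\mu)^{-1}a,\ b,\ h(t)\rho(\mu t)\bigr),\qquad\mu\in\A^1.\]
In the $u$-adic case, $\rho=\tilde hh^{-1}$ is regular over $W_v\times T\times\A^1$, and we use $(\cE,a,\rho(\mu)b,\rho(\mu t)h(t))$.
\end{proof}

\section{Nilpotent sections with a uniform pole}\label{nilp}

We fix a bundle $\cE$ on $Y\times T$ which is trivial over $W_u\times T$ and $W_v\times T$. Our goal is to approximate any root section by a global section of the following kind.

\begin{defin}
Let $w$ be a linear form over $k$ whose zero locus $C_w$ is disjoint from $Z$. A \emph{flipping section of level $n$} along $C_w$ is a section
\[\varphi\in H^0(Y\times T,\ad\cE\otimes\cO(n))\]
with values in the cone $\overline{\mathbb O}=\mathbb O\cup\{0\}$, which vanishes nowhere on $C_w\times T$.
\end{defin}

\subsection{Leading terms}
Given $e_1,\dots,e_p\in G(k)\cdot e$, consider the polynomial map over $k$
\[F(x_1,\dots,x_p)=\Ad\Bigl(\prod_j\exp(x_je_j)\Bigr)e\ \in\ \fg.\]
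Let $d$ be its degree and $F_d$ its homogeneous part of degree $d$. We choose $s=(s_j)\in k^p$ with $F_d(s)\neq0$.

\begin{lem}\label{leading}
Let $A$ be a $k$-algebra, $z\in A$ a non-zero-divisor, $\epsilon\in A^\times$ and $N\ge1$. Let $c_j\in A[1/z]$ satisfy $z^Nc_j\in\epsilon s_j+zA$ for all $j$. Then $z^{Nd}F(c)$ lies in $\fg\otimes A$ and vanishes nowhere on $\Spec A$.
\end{lem}
\begin{proof}
The section is regular and congruent to $\epsilon^dF_d(s)$ modulo $z$. Where $z\ne0$, it is a unit multiple of a conjugate of $e$.
\end{proof}

\subsection{Uniform poles near $Z$}

\begin{lem}\label{local}
Every $v$-adic neighborhood of a root section $\chi$ contains a root section $\chi'$ such that, for some $i\ge0$, the section $u^i\chi'$ extends without zeros over $W_v\times T$. The same holds with $u$ and $v$ exchanged.
\end{lem}
\begin{proof}
Trivialize $\cE$ over $W_v\times T$. By Lemma \ref{poly}(b) we can write $\chi=F(c)$, for suitable $e_j$ and $c_j\in\Lambda[1/uv][L]$. Choose $N\geq1$ with $u^Nc_j\in u\Lambda[1/v][L]$ for all $j$, and put
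\[c'_j=c_j+s_jv^M/u^N,\qquad\chi'=F(c').\]
As $M\to\infty$, the section $\chi'$ tends to $\chi$ in the $v$-adic topology. Lemma \ref{leading} applies with $A=\Lambda[1/v][L]$, $z=u$ and $\epsilon=v^M$.
\end{proof}

We say that $\chi$ is \emph{uniform} if $u^iv^j\chi$ extends without zeros over $(W\smallsetminus Z)\times T$, for some $i,j\geq0$.

\begin{rem}\label{twice}
The conclusion of Lemma \ref{local} only depends on $u^i\chi'$ modulo $u$. It is therefore $u$-adically open among root sections. Applying the lemma twice, we can make any root section uniform by an arbitrarily small $v$-adic perturbation, followed by an arbitrarily small $u$-adic one.
\end{rem}

\subsection{Globalization}

\begin{prop}\label{global}
Let $\chi$ be a uniform root section, and let $n_0$ be an integer. Every $v$-adic neighborhood of $\chi$ contains a root section of the form $\epsilon\varphi/w^n$, where $\epsilon\in\Lambda[1/uv]^\times$ and $\varphi$ is a flipping section of level $n\ge n_0$ along some $C_w$.
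\end{prop}

\begin{proof}
\emph{Step 1: the curve $C_w$.} Choose an open neighborhood $W'$ of $Z$ in $X$ with the following two properties: $u^iv^j\chi$ extends without zeros over $(W'\smallsetminus Z)\times T$, and $\chi=e$ in some trivialization over $(W'\cap U\cap V)\times T$. The complement of $W'$ meets the closed fiber of $C_u\cup C_v$ in a finite set. For a general linear form $w$ over $k$, the curve $C_w$ is thus geometrically irreducible and disjoint from $Z$, and
\[P:=C_w\cap(C_u\cup C_v)\subset W'.\]
Let $\Lambda'$ be the semi-local ring of $X$ at the closed points of $Z\cup P$. Changing $\ell$ if necessary, we assume it invertible on $\Lambda'$. The element $uv$ lies in the Jacobson radical of $\Lambda'$, and Lemma \ref{acyclic} applies to $\Lambda'$.

\emph{Step 2: a first nilpotent section.} By Lemma \ref{poly}(a) and Corollary \ref{sl2}, the restriction of $\cE$ to $(U\cap V)\times T$ is induced from an $\SL_2$-bundle on $U\cap V$. We view the latter as a rank two vector bundle $\mathcal F$ with trivial determinant.

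By Lemma \ref{acyclic}, $\mathcal F$ is trivial over $\Lambda'[1/uv]$. Gluing it with the trivial bundle near $Z\cup P$, we extend it to an open subset of $X$ containing $C_w\cup Z$, and then to a coherent sheaf on $X$. For $m\gg0$, a general section $\sigma$ of $\mathcal F(m)$ has no zero on the closed fiber of $C_w\cup Z$, hence none on $C_w\cup Z$. We take $2m\ge n_0$.

Using $\operatorname{Sym}^2\mathcal F=\ad\mathcal F\subset\ad\cE$, we obtain a section $\varphi_0=\sigma^2$ of $\ad\cE(2m)$ over $(U\cap V)\times T$, with no zero above $C_w$. Complete $\sigma/\ell^m$ to a basis of $\mathcal F$ over $\Lambda'$ of determinant one. This gives a trivialization $\theta$ of $\cE$ over $\Spec\Lambda'[1/uv]\times T$ such that $\varphi_0=\ell^{2m}\theta(e)$.

\emph{Step 3: moving the poles.} By Lemma \ref{poly}(b), we have $\chi=\theta(F(c))$ for suitable $e_j$ and $c_j\in\Lambda'[1/uv][L]$. Choose a form $q_0$ over $R$, divisible by $\ell$ and invertible on $\Lambda'$, such that $\theta$ and the $c_j$ are defined over $(U\cap V)\smallsetminus\{q_0=0\}$. The zeros of $q_0$ on the closed fiber of $C_w$ form a finite set $\Sigma$, disjoint from $P$.

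Fix a large integer $M$. Let $Q$ be a power of $q_0$, of degree $>2M$, such that the sections $Q\,\theta(e_j)$ and $Q\,c_j\theta(e_j)$ are regular over $(U\cap V)\times T$. Let $y$ be a form of degree $\deg Q-2M$ with no zero on $\Sigma$. We define
\[q=Q+(uv)^My,\qquad\delta=Q/q,\qquad c'_j=\delta c_j+s_j\,\delta(1-\delta),\qquad\chi'=\theta(F(c')).\]
The form $q$ is invertible on $\Lambda'$, and $1-\delta\in(uv)^M\Lambda'$. Hence $c'_j-c_j\in(uv)^{M-M_0}\Lambda'[L]$, with $M_0$ independent of $M$. For $M$ large, $\chi'$ is therefore a root section in the given neighborhood, and
\begin{equation}\label{cong}
u^iv^j\chi'\equiv u^iv^j\chi\pmod{uv}\qquad\text{over }(\Spec\Lambda'\smallsetminus Z)\times T.
\end{equation}
Now consider the rational section
\[\varphi=u^iv^j\,q^{2d}\,\ell^{2m}\,\chi'\]
of $\ad\cE(n)$, where $n=i+j+2d\deg Q+2m$. Here $u,v,q,\ell$ are regarded as forms. Over $W_{uv}$, it is a unit multiple of $w^n\chi'$.

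\emph{Step 4: $\varphi$ is a flipping section.} Let $x$ be a closed point of $C_w$. We claim that $\varphi$ is regular and nowhere zero over $\Spec\cO_{X,x}\times T$. There are three cases.
\begin{itemize}
\item If $x\in P$, then $q$ and $\ell$ are units at $x$. The claim follows from \eqref{cong} along $uv=0$. Elsewhere, $\chi'$ is conjugate to $e$.
\item If $x\notin P$ and $q(x)\ne0$, the nilpotent sections $c'_j\theta(e_j)$ are regular at $x$, by the choice of $Q$. The claim follows from the identity
\[\ell^{2m}\chi'=\Ad\Bigl(\prod_j\exp\bigl(c'_j\theta(e_j)\bigr)\Bigr)\varphi_0.\]
\item If $q(x)=0$, then $x\notin P$, so $uv$ is a unit at $x$. Also $Q(x)\neq0$, since otherwise $x\in\Sigma$ and $y(x)=0$. Thus $\theta$ and the $c_j$ are regular at $x$, and $\ell$ is a unit there. We have
\[q^2c'_j=qQc_j+s_jQ(q-Q)\equiv-Q^2s_j\pmod q.\]
The claim follows from Lemma \ref{leading}, with $z=q$ and $N=2$.
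\end{itemize}
Hence $\varphi$ is regular and nowhere zero over $\Omega\times T$, for some open set $\Omega\supset C_w$. Since $C_w$ is ample, $X\smallsetminus\Omega$ is finite over $R$. The scheme $Y\times T$ is smooth of relative dimension two over $\Spec R\times T$, so it has depth $\geq2$ along the complement of $\Omega\times T$. Therefore $\varphi$ extends to $Y\times T$. This scheme is reduced, so $\varphi$ takes values in $\overline{\mathbb O}$ everywhere.
\end{proof}

\section{Flips and representability}\label{flips}

\subsection{The flip}
Let $\varphi$ be a flipping section of level $n$ along $C_w$, and put $\psi=\varphi/w^n$. This is a section of $\ad\cE$ with a pole of order $n$ along $C_w$.

\begin{lem}\label{flip}
There is a bundle $(\cE_\lambda)$ on $Y\times T\times\A^1$, identified with $\cE$ away from $C_w$, such that:
\begin{enumerate}
\item[(a)] the identification extends to an isomorphism $\cE_1\simeq\cE$;
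\item[(b)] $\psi$ extends to a homomorphism $\cO(nC_w)\to\ad\cE_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Take one copy of $\cE\times\A^1$ over $\{w\ne0\}$ and one over $\{\lambda\ne0\}$. Glue the first to the second by $\exp((\lambda^{-1}-1)\psi)$. This defines a bundle outside $\{w=\lambda=0\}$, which satisfies (a).

The missing locus is cut out by a regular sequence of length two, and $G$ is affine. An extension across it is thus unique up to unique isomorphism, and can be constructed \'etale locally. The orbit map $G\to\mathbb O$ is smooth. So, \'etale locally near $C_w\times T$, we can trivialize $\cE$ in such a way that $\psi=e/x$, where $x$ is an equation of $nC_w$. In $\SL_2\subset G$ we have
\[\begin{pmatrix}1&(\lambda^{-1}-1)/x\\0&1\end{pmatrix}N_\lambda=\begin{pmatrix}\lambda^{-1}&0\\x&\lambda\end{pmatrix},\qquad\text{where }\ N_\lambda=\begin{pmatrix}1&(\lambda-1)/x\\x&\lambda\end{pmatrix}.\]
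The matrix $N_\lambda$ is regular where $w\neq0$, and the right hand side of the first equation is regular where $\lambda\ne0$. Together they trivialize the glued bundle, which therefore extends. It is generically trivial over each simplex, since $\cE$ is. In this trivialization, at $\lambda=0$, the section $\psi$ becomes
\[N_0^{-1}\begin{pmatrix}0&1/x\\0&0\end{pmatrix}N_0=\begin{pmatrix}0&0\\-x&0\end{pmatrix}.\]
This proves (b).
\end{proof}

\subsection{Removing a letter}

\begin{prop}\label{remove}
Let $(\cE,a,b,h)$ be a gluing datum with $h(t)=h'(t)\exp(tf\psi)$. Assume that $f\in I\cdot\Lambda[1/uv][L]$, that $\psi=\varphi/w^n$ for a flipping section $\varphi$, and that $H^2(X,\cO(n))=0$. Then the datum is homotopic to one whose path is $\jmath\,h'\jmath^{-1}$, for some isomorphism $\jmath$ of bundles over $W_{uv}\times T$.
\end{prop}
\begin{proof}
Since $C_w$ does not meet $W$, the triple $(a,b,h)$ makes sense on the whole family of Lemma \ref{flip}. This family is thus a homotopy, and we may assume that $\psi$ extends to a homomorphism $\cO(nC_w)\to\ad\cE$.

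Compute $H^2(X,\cO(nC_w))=0$ with the cover $U,V,W$. We find that
\[\Gamma(U\cap V,\cO(nC_w))\oplus\Lambda[1/u]\oplus\Lambda[1/v]\longrightarrow\Lambda[1/uv]\]
is onto. After tensoring with $I$ over $k$, we can write $f=c+f_u+f_v$ accordingly, with all three terms vanishing over $T_0$. The sections $c\psi$, $f_u\psi$ and $f_v\psi$ of $\ad\cE$ are regular over $U\cap V$, $W_u$ and $W_v$ respectively.

For $\mu\in\A^1$, let $\cE^\mu$ be obtained by regluing $\cE|_U$ and $\cE|_V$ along $\exp(\mu c\psi)$. It comes with isomorphisms $\iota_U,\iota_V\colon\cE\to\cE^\mu$ over $U$ and $V$ such that $\iota_V^{-1}\iota_U=\exp(\mu c\psi)$. Put
\[\jmath_u=\iota_U\exp(\mu f_u\psi),\qquad\jmath_v=\iota_V\exp(-\mu f_v\psi).\]
These are isomorphisms over $W_u$ and $W_v$, and $\jmath_v^{-1}\jmath_u=\exp(\mu f\psi)$. It follows that
\[(\jmath_vb)(\jmath_ua)^{-1}=\jmath_v\,h'(1)\exp\bigl((1-\mu)f\psi\bigr)\,\jmath_v^{-1}.\]
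Therefore
\[\Bigl(\cE^\mu,\ \jmath_ua,\ \jmath_vb,\ \jmath_v\,h'(t)\exp\bigl((1-\mu)tf\psi\bigr)\,\jmath_v^{-1}\Bigr)\]
is a gluing datum over $T\times\A^1$, strict over $T_0\times\A^1$. It equals the given datum at $\mu=0$, and has the required form at $\mu=1$.
\end{proof}

\subsection{Proofs of the representability statements}\label{proofs}

\begin{proof}[Proof of Theorem \ref{straighten}]
By Lemma \ref{word} we may assume that $h$ is a product of letters, and we argue by induction on their number. Let $\exp(tf\chi)$ be the last one. Lemma \ref{perturb} allows us to perturb $\chi$ without changing $\cE$ or the other letters. By Remark \ref{twice}, we may assume $\chi$ uniform. By Proposition \ref{global}, we may further assume that $\chi=\epsilon\varphi/w^n$ with $H^2(X,\cO(n))=0$.

Proposition \ref{remove}, applied with $\epsilon f$ in place of $f$, removes this letter. The other letters are transported by an isomorphism, so they remain letters. When no letter is left, the datum is strict.
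\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The space $\cM(W)$ is connected by Lemma \ref{acyclic}. By Proposition \ref{model}, it is enough to prove that $\cD^{\mathrm{str}}(\Delta^\bullet)\subset\cD(\Delta^\bullet)$ is a weak equivalence.

Consider a continuous map from $(D^p,S^{p-1})$ to the realization of this pair, with $p\ge0$. By simplicial approximation, it is homotopic to a simplicial map from an iterated barycentric subdivision $(L,K)$ of the $p$-simplex and its boundary. This is a compatible family of gluing data over the simplices of $L$. By Lemma \ref{poly}(a), the underlying bundles are constant over $U$ and over $V$. Their transition functions, as well as $a$, $b$ and $h$, then glue over $\Delta(L)$. We obtain a datum over $T=\Delta(L)$, strict over $T_0$.

A datum over $T\times\A^1$ which is strict over $T_0\times\A^1$ defines a simplicial homotopy of maps of pairs. So Theorem \ref{straighten} compresses our map into $\cD^{\mathrm{str}}(\Delta^\bullet)$, and the inclusion is a weak equivalence. The last assertion of Theorem \ref{A} holds because test rings compute the stalks for the Nisnevich topology.
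\end{proof}

\begin{proof}[Proof of the Corollary]
Take $R=k$ in Theorem \ref{A}. The set of concordance classes is $\pi_0\cM(X)$. By (F4) and Lemma \ref{cd}, it equals $H^2(X,\pi_2BG)$. Finally, $H^2(X,\mathbf K_2^M)=\mathrm{CH}_0(X)$ and $H^2(X,\mathbf K_2^{MW})=\widetilde{\mathrm{CH}}{}^2(X)$.
\end{proof}

\section{Betti realization}\label{betti}

In this section $k=\C$, and $X$ is again a surface over $\C$.

\subsection{Recollection on realization}
Let $\Bet$ be the colimit preserving functor on presheaves of spaces on smooth schemes that extends $S\mapsto S^\an$. It inverts motivic equivalences (\cite{DI}) and preserves finite products, hence bar constructions. It therefore preserves fiber sequences of Nisnevich sheaves with connected base, and it commutes with $\Omega^\infty$ on connective sheaves of spectra. It also preserves $n$-connected maps of sheaves, because its right adjoint preserves truncated maps.

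The homotopy type of a stack $\mathcal X$ locally of finite type is $|\mathcal X|=\operatorname{colim}_{S\to\mathcal X}S^\an$, where $S$ runs through all schemes of finite type (see \cite{Bl}).

\begin{lem}\label{hdescent}
We have $|\mathcal X|\simeq\Bet(\mathcal X)$, where $\mathcal X$ is restricted to smooth schemes on the right. Moreover, $|\Bun_G(X)|\simeq\Bet\,\cB(X\times-)$.
\end{lem}
\begin{proof}
For a truncated space $N$, the presheaf $S\mapsto\Map(S^\an,N)$ has descent for open covers and for proper surjections. It is thus a truncated $h$-sheaf. By passing to the Postnikov limit, it is a hypercomplete $h$-sheaf for every space $N$. Smooth schemes form a basis of the $h$-topology, by resolution of singularities. This gives the first claim, and shows that $\Bet$ inverts $h$-local equivalences.

The map $\cB(X\times-)\to\Bun_G(X)$ is a monomorphism on smooth schemes, so it remains to check that it is $h$-locally surjective. Let $\cE$ be any bundle on $X\times S$, with $S$ smooth and connected. De Jong, He and Starr (\cite{dJHS}) proved that a torsor under a simply connected semisimple group over the function field of a surface over an algebraically closed field is trivial. So $\cE$ becomes generically trivial over a finite extension of $\C(S)$, hence over a smooth alteration of $S$.
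\end{proof}

For an open subset $X_0\subset X$, possibly empty, let $A$ be the cofiber of $(X_0)_+\to X_+$. For a pointed motivic space $\cY$, the internal mapping space comes with a comparison map
\[\gamma_{\cY}\colon\ \Bet\,\underline{\Map}_*(A,\cY)\longrightarrow\Map_*(\Bet A,\Bet\cY).\]
There is a similar map $\gamma_E$ for a motivic $S^1$-spectrum $E$. We shall prove that $\gamma_{BG}$ is an equivalence.

Let $\SHS$ and $\SH$ be the categories of motivic $S^1$-spectra and $\mathbb P^1$-spectra, and let $\omega^\infty\colon\SH\to\SHS$ be the right adjoint of stabilization. Let $\SHS(q)$ and $\SHe(q)$ be the localizing subcategories generated by the objects $\Gm^{\wedge q}\wedge\Sigma^\infty S_+$ with $S$ smooth. These generators define $t$-structures, whose connective objects have $q$-connective realizations. We need three facts.
\begin{itemize}
\item[(S1)] An object of $\SHS(q)$ or $\SHe(q)$ is connective for this $t$-structure if and only if it is connective for the homotopy $t$-structure. The functor $\omega^\infty$ sends $\SHe(q)$ to $\SHS(q)$, and is $t$-exact there (\cite[\S\,6]{BY}, based on \cite{Le}).
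\item[(S2)] In characteristic zero, $\omega^\infty$ is an equivalence between the hearts of $\SHe(2)$ and $\SHS(2)$ (\cite[\S\,4]{Ba}).
\item[(S3)] The fiber $\mathbb I$ of the unit $\mathbf 1\to H\Z$ is a connective object of $\SHe(1)$. Indeed, $H\Z$ is the zeroth slice of $\mathbf 1$ (Voevodsky, see \cite{Le}), and the unit is onto on $\pi_0$.
\end{itemize}

\subsection{Effectivity of $BG$}

\begin{lem}\label{effective}
The reduced suspension spectrum $\Sigma^\infty BG$ lies in $\SHS(2)$.
\end{lem}
\begin{proof}
By the bar filtration, it is enough to treat $\Sigma^\infty G$. Let $r$ be the rank, and let $\mu\colon G'=\SL_2^r\to G$ be the product of the simple root homomorphisms. Since $\SL_2\simeq S^1\wedge\Gm^{\wedge2}$, we have $\Sigma^\infty G'\in\SHS(2)$.

Let $\Delta_1,\dots,\Delta_r$ be the principal minors on $G$. The function $\Delta_i\circ\mu$ is the upper left entry of the $i$-th factor. Let $G_\circ\subset G$ and $G'_\circ\subset G'$ be the open sets where at most one of these $r$ functions vanishes. Their complements have codimension $\geq2$. By purity, both inclusions become equivalences modulo $\SHS(2)$.

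The set $G_\circ$ is the union of the Bruhat cells $B^-\dot sB$, where $s$ is the identity or a simple reflection. The map $\mu$ is transverse to these cells, and their preimages are the corresponding cells of $G'_\circ$. Each cell is a trivial affine space bundle over a translate of the maximal torus, and $\mu$ maps the translate in $G'$ isomorphically onto the one in $G$. By purity again, $\Sigma^\infty_+G'_\circ\to\Sigma^\infty_+G_\circ$ is an equivalence. So $\Sigma^\infty G'\to\Sigma^\infty G$ is an equivalence modulo $\SHS(2)$.
\end{proof}

\subsection{The stable comparison}

\begin{lem}\label{omega}
If $N\in\SHe(0)$ is bounded below, the counit induces an equivalence $\Bet\,\omega^\infty N\to\Bet N$.
\end{lem}
\begin{proof}
Both sides preserve colimits. For $N=H\Z\wedge\Sigma^\infty S_+$ with $S$ smooth and affine, $\omega^\infty N$ is the Suslin complex of $\Z_{\mathrm{tr}}(S)$. This presheaf is the group completion of $\coprod_n\operatorname{Sym}^nS$ (\cite{SV}). The claim then follows from Lemma \ref{hdescent} and the Dold--Thom theorem. It therefore holds for $H\Z\wedge N'$, whenever $N'$ is effective.

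In general, we may assume $N$ connective. The cofiber of $\mathbb I^{\wedge q}\wedge N\to N$ is a finite extension of objects $H\Z\wedge N'$ as above. By (S3) and (S1), both sides are $q$-connective for $\mathbb I^{\wedge q}\wedge N$. We conclude by letting $q$ tend to infinity.
\end{proof}

\begin{lem}\label{stable}
If $E\in\SHS(2)$ is connective, then $\gamma_E$ is an equivalence.
\end{lem}
\begin{proof}
We first note that $A$ is dualizable in $\SH$, with dual $A^\vee\in\SHe(-2)$. Indeed, choose a normal crossings compactification of $X_0$. It exhibits $A$ as a finite extension of shifts of Thom spectra of normal bundles of smooth projective subvarieties in smooth surfaces. By Atiyah duality, their duals are Thom spectra of virtual rank $-2$.

Suppose that $E=\omega^\infty N$, with $N\in\SHe(2)$ bounded below. Then
\[\underline{\Hom}(A,E)=\omega^\infty(A^\vee\wedge N),\]
and $A^\vee\wedge N$ is effective and bounded below. By Lemma \ref{omega}, $\gamma_E$ is identified with the equivalence $\Bet(A^\vee\wedge N)\simeq(\Bet A)^\vee\wedge\Bet N$.

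By (S2), the lemma therefore holds for all truncations $\tau_{<n}E$ in $\SHS(2)$. For $\tau_{\ge n}E$, the source of $\gamma$ is $(n-2)$-connective by Lemma \ref{cd}, and its target is $(n-4)$-connective. Let $n$ tend to infinity.
\end{proof}

\subsection{The unstable comparison}

\begin{prop}\label{unstable}
The map $\gamma_{BG}$ is an equivalence.
\end{prop}
\begin{proof}
Let $\cY$ be the presheaf of sectionwise simply connected covers of $BG$. By (F4), it is Nisnevich locally equivalent to $BG$. Apply sectionwise the Goodwillie tower of the identity functor (\cite{Go,Jo}). We obtain presheaves of simply connected spaces $P_n$ and maps $\cY\to P_n$ whose connectivity tends to infinity. We have $P_1=\Omega^\infty\Sigma^\infty\cY$, and for $n\ge2$ there are fiber sequences
\[P_n\longrightarrow P_{n-1}\longrightarrow\Omega^\infty E_n,\qquad E_n=\Sigma\bigl(\partial_n\wedge\Sigma^\infty\cY^{\wedge n}\bigr)_{h\Sigma_n}.\]
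Here $\partial_n$ is a wedge of spheres of dimension $1-n$, so $E_n$ is $(n+2)$-connective.

Motivic localization preserves connectivity and fiber sequences with simply connected base (\cite[Chapter 6]{Mo}, \cite[\S\,2.3]{AWW}). Hence it also commutes with $\Omega^\infty$ on $1$-connective spectra. We may thus localize the whole tower, and we keep the same notation. By Lemma \ref{effective}, the spectra $\Sigma^\infty\cY$ and $E_n$ lie in $\SHS(2)$.

By Lemma \ref{cd}, $\underline{\Hom}(A,-)$ lowers connectivity by at most two. It follows that $\underline{\Hom}(A,\Sigma^\infty\cY)$ and $\underline{\Hom}(A,E_n)$ are connective, so $\Bet$ commutes with $\Omega^\infty$ on them. Lemma \ref{stable} then shows that $\gamma$ is an equivalence for $P_1$ and for every $\Omega^\infty E_n$.

For $n\geq 2$, the sheaf $\underline{\Map}_*(A,\Omega^\infty E_n)$ is connected. Hence the source and the target of $\gamma$ both preserve the fiber sequences above. By induction, $\gamma_{P_n}$ is an equivalence for all $n$. Finally, $BG\to P_n$ induces maps of arbitrarily high connectivity on the source of $\gamma$, by Lemma \ref{cd}, and on its target, since $\Bet A$ is a finite complex.
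\end{proof}

\subsection{Proofs of Theorems \ref{B} and \ref{C}}

\begin{proof}[Proof of Theorem \ref{B}]
Lemma \ref{hdescent}, Theorem \ref{A}, and Proposition \ref{unstable} with $A=X_+$ give equivalences
\[|\Bun_G(X)|\simeq\Bet\,\cB(X\times-)\simeq\Bet\,\underline{\Map}(X,BG)\simeq\Map(X^\an,BG^\an).\]
The composite is adjoint to the realization of the evaluation map, so it classifies the universal bundle.

The space $BG^\an$ is $3$-connected with $\pi_4=\Z$. The components of the mapping space are thus indexed by $H^4(X^\an,\Z)=\Z$, which proves (1). The classes $x_i$ define a rational equivalence $BG^\an\to\prod_iK(\Q,2d_i)$. Since $X^\an$ is a finite complex, it induces a rational equivalence on each component of the mapping space (\cite{HMR}). Assertion (2) now follows from Thom's formula
\[\Map(X^\an,K(\Q,n))\simeq\prod_{j\le n}K(H^j(X^\an,\Q),n-j).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
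Put $X_0=X\smallsetminus D$. On smooth schemes, $\Gr_D$ is the fiber of $\cB(X\times-)\to\cB(X_0\times-)$. Since $X_0$ is affine, (F1) and (F2) show that $\Sing\Gr_D(R)$ is the homotopy fiber of $\Sing\cB(X_R)\to\cM((X_0)_R)$, for every test ring $R$. By Theorem \ref{A}, the map $\Gr_D\to\underline{\Map}_*(A,BG)$ is therefore a motivic equivalence.

Lemma \ref{hdescent} and Proposition \ref{unstable} give the homotopy type of $\Gr_D$, compatibly with the map to $\Bun_G(X)$. The divisor $D$ is connected because its complement is affine, so $H^4(X,X_0;\Z)=H_0(D,\Z)=\Z$. The cohomology is computed as in the previous proof, using Alexander duality and the naturality of K\"unneth components.
\end{proof}

\begin{thebibliography}{BHMM}

\bibitem[ABH]{ABH} A. Asok, T. Bachmann, M. J. Hopkins, \emph{On $\mathbb P^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.

\bibitem[AHW1]{AHW1} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, I: vector bundles}, Duke Math. J. 166 (2017).

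\bibitem[AHW2]{AHW2} A. Asok, M. Hoyois, M. Wendt, \emph{Affine representability results in $\A^1$-homotopy theory, II: principal bundles and homogeneous spaces}, Geom. Topol. 22 (2018).

\bibitem[AKW]{AKW} A. Asok, S. Kebekus, M. Wendt, \emph{Comparing $\A^1$-$h$-cobordism and $\A^1$-weak equivalence}, arXiv:1410.3038.

\bibitem[AWW]{AWW} A. Asok, K. Wickelgren, B. Williams, \emph{The simplicial suspension sequence in $\A^1$-homotopy}, Geom. Topol. 21 (2017).

\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).

\bibitem[Ba]{Ba} T. Bachmann, \emph{The zeroth $\mathbb P^1$-stable homotopy sheaf of a motivic space}, J. Inst. Math. Jussieu 22 (2023); arXiv:2003.12021.

\bibitem[BY]{BY} T. Bachmann, M. Yakerson, \emph{Towards conservativity of $\Gm$-stabilization}, Geom. Topol. 24 (2020).

\bibitem[Bl]{Bl} A. Blanc, \emph{Topological $K$-theory of complex noncommutative spaces}, Compos. Math. 152 (2016).

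\bibitem[BHMM]{BHMM} C. Boyer, J. Hurtubise, B. Mann, R. J. Milgram, \emph{The topology of instanton moduli spaces, I: the Atiyah--Jones conjecture}, Ann. of Math. 137 (1993).

\bibitem[CHK]{CHK} J.-L. Colliot-Th\'el\`ene, R. Hoobler, B. Kahn, \emph{The Bloch--Ogus--Gabber theorem}, Fields Inst. Commun. 16 (1997).

\bibitem[dJHS]{dJHS} A. J. de Jong, X. He, J. Starr, \emph{Families of rationally simply connected varieties over surfaces and torsors for semisimple groups}, Publ. Math. IH\'ES 114 (2011).

\bibitem[dAN]{dAN} P. L. del Angel, F. Neumann, \emph{Rational homotopy and Hodge theory of moduli stacks of principal $G$-bundles}, arXiv:2405.17113.

\bibitem[DI]{DI} D. Dugger, D. Isaksen, \emph{Topological hypercovers and $\A^1$-realizations}, Math. Z. 246 (2004).

\bibitem[FP]{FP} R. Fedorov, I. Panin, \emph{A proof of the Grothendieck--Serre conjecture on principal bundles over regular local rings containing infinite fields}, Publ. Math. IH\'ES 122 (2015).

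\bibitem[FHW]{FHW} E. Friedlander, C. Haesemeyer, M. Walker, \emph{Techniques, computations, and conjectures for semi-topological $K$-theory}, Math. Ann. 330 (2004).

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Contractibility of the space of rational maps}, Invent. Math. 191 (2013).

\bibitem[Go]{Go} T. Goodwillie, \emph{Calculus II: analytic functors}, $K$-Theory 5 (1992); \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003).

\bibitem[HMV]{HMV} B. Hennion, V. Melani, G. Vezzosi, \emph{A flag version of Beilinson--Drinfeld Grassmannian for surfaces}, arXiv preprint (2022).

\bibitem[HMR]{HMR} P. Hilton, G. Mislin, J. Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland (1975).

\bibitem[HY]{HY} A. Hogadi, S. Yadav, \emph{$\A^1$-connectivity of moduli of vector bundles on a curve}, arXiv:2110.05799.

\bibitem[Jo]{Jo} B. Johnson, \emph{The derivatives of homotopy theory}, Trans. Amer. Math. Soc. 347 (1995).

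\bibitem[Le]{Le} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).

\bibitem[Mo]{Mo} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052 (2012).

\bibitem[MS]{MS} F. Morel, A. Sawant, \emph{Cellular $\A^1$-homology and the motivic version of Matsumoto's theorem}, Adv. Math. 434 (2023); arXiv:2007.14770.

\bibitem[Sch]{Sch} R. L. E. Schwarzenberger, \emph{Vector bundles on algebraic surfaces}, Proc. London Math. Soc. 11 (1961).

\bibitem[St]{St} A. Stavrova, \emph{Homotopy invariance of non-stable $K_1$-functors}, J. $K$-Theory 13 (2014).

\bibitem[Str]{Str} S. A. Str{\o}mme, \emph{Deforming rank two vector bundles on $\mathbb P^2$}, Math. Ann. 263 (1983).

\bibitem[SV]{SV} A. Suslin, V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. 123 (1996).

\bibitem[Ta]{Ta} C. H. Taubes, \emph{The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989).

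\bibitem[Te]{Te} C. Teleman, \emph{Borel--Weil--Bott theory on the moduli stack of $G$-bundles over a curve}, Invent. Math. 134 (1998).

\end{thebibliography}

\end{document}
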